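\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{introthm}{Theorem}

\def\F{{\mathbb{F}}}
\def\Kb{{\overline{K}}}
\def\rank{{\mathrm{rank}}}
\def\CC{{\mathrm{CC}}}
\def\mc{{\mathrm{mc}}}
\def\Tr{{\mathrm{Tr}}}

\begin{document}

\title{On the Log-Rank Conjecture for Polynomials\\ of Bounded Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to a constant factor, the communication complexity
of every two-party function that is a polynomial of bounded degree
over a fixed prime field. Our results are the following.
\begin{enumerate}
\item If a Boolean function $f(x,y)$ has degree at most $d$ over
$\F_p$, and its communication matrix has real rank $r\geq 2$, then
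its deterministic communication complexity is
$\Theta_{p,d}(\log r)$. So the log-rank conjecture holds for these
functions, with exponent one.

\item Over $\F_2$ the rank can be replaced by the sign rank or by
the margin complexity. Hence the deterministic, randomized, quantum
and unbounded error complexities of a bounded degree polynomial
agree up to constant factors.
\end{enumerate}
For bounded degree the conjecture was known for XOR functions
$f(x,y)=g(x+y)$, by work of Tsang, Wong, Xie and Zhang, and a linear
bound for that case was recently given by Zhang. We assume nothing
about the way in which $f$ depends on its two inputs.

The proof lifts $f$ to polynomials over an infinite field whose
matrices of mixed partial derivatives have rank $O(\log r)$. We show
that such polynomials vanish on a product of two varieties, each
defined by $O(\log r)$ equations, and we use these varieties to lower
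the degree with a short exchange of messages.
\end{abstract}

\section{Introduction}

Alice holds $x$, Bob holds $y$, and they wish to evaluate a low
degree polynomial $f(x,y)$. If $f$ is bilinear over $\F_2$ then the
cost is well understood. A bilinear form of rank $k$ is the inner
product of two $k$-bit strings, and it takes $\Theta(k)$ bits in all
the standard models. Is there an equally exact answer for higher
degree? The natural candidate is the logarithm of the real rank.

\begin{definition}
For a function $f$ on a finite product $A\times B$, let $\CC(f)$ be
the least number of bits exchanged, in the worst case, by a
deterministic protocol after which both players know $f(x,y)$. If $f$
is Boolean, let $\rank(f)$ be the rank over the reals of the matrix
$(f(x,y))_{x,y}$.
\end{definition}

Mehlhorn and Schmidt \cite{MS82} showed that
$\CC(f)\geq\log\rank(f)$. The log-rank conjecture of Lov\'asz and
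Saks \cite{LS88} asserts that $\CC(f)$ is at most polynomial in
$\log\rank(f)$. For general functions, Lovett \cite{Lovett16} proved
the bound $O(\sqrt{\rank(f)}\log\rank(f))$, and Sudakov and Tomon
\cite{ST} removed the logarithm. The exponent in the conjecture must
be at least two, by G\"o\"os, Pitassi and Watson \cite{GPW18} (see
also \cite{Pabbaraju26}).

Much of the work on special cases concerns composed functions, such
as AND functions \cite{KLMY21} and XOR functions $f(x,y)=g(x+y)$.
Tsang, Wong, Xie and Zhang \cite{TWXZ13} proved that an XOR function
of degree $d\geq3$ over $\F_2$ has
$\CC(f)=O(2^{d^2/2}\log^{d-2}\rank(f))$. Zhang \cite{Zhang14} gave a
quantum protocol of cost $O(2^d\log\rank(f))$ for the same functions,
and very recently obtained a classical bound of the same shape.

\begin{thm}[\cite{Zhang26}]\label{thm:zhang}
Let $g:\F_2^n\to\F_2$ have degree $d\geq2$ and let $f(x,y)=g(x+y)$.
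Then $\CC(f)=O(4^d\log\rank(f))$.
\end{thm}

These classical protocols are parity decision trees, and they rely on
the fact that the rank of an XOR function is its Fourier sparsity.
For a general polynomial, linear messages are not enough. For
example, if $a$ and $b$ are quadratic forms of full rank in $n$
variables, then $a(x)b(y)$ has rank one, but it is not constant on
any affine subspace of codimension $o(n)$. A protocol for general
polynomials therefore has to find nonlinear functions of the inputs
to send.

We also consider two measures that can be far smaller than the rank.

\begin{definition}
Let $f$ be Boolean. Its sign rank $\rank_\pm(f)$ is the least rank of
a real matrix $N$ with $(-1)^{f(x,y)}N_{x,y}>0$ for all $x,y$. Its
margin complexity $\mc(f)$ is the least value of
$\max_{x,y}\|u_x\|\|v_y\|$ over real vectors with
$(-1)^{f(x,y)}\langle u_x,v_y\rangle\geq1$ for all $x,y$.
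\end{definition}

Up to additive constants, $\log\rank_\pm(f)$ is the unbounded error
communication complexity \cite{PS86}, and $\log\mc(f)$ is a lower
bound for bounded error quantum protocols with shared entanglement
\cite{LS09}. In general neither controls $\CC(f)$, as both are
bounded for the equality function. Even the analog of the log-rank
conjecture for approximate rank and randomized protocols is false
\cite{CMS20}.

\subsection{Our results}

Our first result proves the log-rank conjecture, with exponent one,
for all functions of bounded degree over a fixed prime field.

\begin{introthm}[log-rank for bounded degree]\label{thm:rank}
For every prime $p$ and every $d$ there is a constant $C$ such that
the following holds. If $f:\{0,1\}^n\times\{0,1\}^n\to\{0,1\}$ is
computed by a polynomial of degree at most $d$ over $\F_p$, then
$$\CC(f)\leq C\log(\rank(f)+2)\;.$$
\end{introthm}

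By \cite{MS82} this is tight up to the value of $C$, and by
\cite{GPW18} it is false if $C$ is not allowed to depend on $d$. Our
second result shows that over $\F_2$ much weaker assumptions suffice.

\begin{introthm}[sign rank and margin]\label{thm:sign}
For every $d$ there is a constant $C$ such that every
$f:\F_2^n\times\F_2^n\to\F_2$ of degree at most $d$ satisfies
$$\CC(f)\leq C\left(1+\log\min\{\rank_\pm(f),\mc(f)\}\right)\;.$$
\end{introthm}

Thus randomness, nondeterminism, entanglement and unbounded error
each save at most a constant factor on a bounded degree polynomial
over $\F_2$. The log-approximate-rank conjecture also holds for these
functions, since approximate rank bounds sign rank.

Both theorems are cases of one statement. Let $\omega=e^{2\pi i/p}$.
For finite nonempty sets $A,B$ and $g:A\times B\to\F_p$, let $M_g$ be
the matrix $(\omega^{g(a,b)})_{a,b}$ and let $\|M_g\|$ be its
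spectral norm.

\begin{definition}\label{def:admissible}
A real valued measure $\mu$, defined on all such functions $g$, is
admissible if it has the following three properties.
\begin{enumerate}
\item If $g'(a,b)=g(\sigma(a),\sigma'(b))$ for some maps
$\sigma,\sigma'$, then $\mu(g')\leq\mu(g)$.
\item $\mu(g+g')\leq\mu(g)\mu(g')$.
\item $\mu(g)\geq\sqrt{|A||B|}/\|M_g\|$. In particular
$\mu(g)\geq1$.
\end{enumerate}
\end{definition}

\begin{introthm}[general form]\label{thm:general}
For every prime $p$ and every $d$ there is a constant $C$ such that,
for every admissible $\mu$ and every $f:\F_p^n\times\F_p^n\to\F_p$ of
degree at most $d$,
$$\CC(f)\leq C(1+\log\mu(f))\;.$$
The protocol has at most $C$ rounds.
\end{introthm}

Our constant grows with $d$ much faster than the one in
Theorem~\ref{thm:zhang}. The results do not settle the log-rank
conjecture for unbounded degree.

\begin{remark}
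Interaction is necessary for $d\geq3$. Over $\F_2$, consider
$\sum_{I}x_I\prod_{i\in I}y_i$, where $I$ ranges over the
$(d-1)$-subsets of $[k]$ and the $x_I$ are independent variables. Add
a copy on new variables with the roles of the players exchanged. The
sum has complexity $O(k)$. Its matrix has at least
$2^{\binom{k}{d-1}}$ distinct rows and as many distinct columns, so a
one-way protocol needs $\binom{k}{d-1}$ bits.
\end{remark}

\subsection{Proof Technique}

Let $h=1+\log\mu(f)$. Suppose that a polynomial $F$ vanishes on a
rectangle $A\times B$ of density $2^{-O(h)}$. Then $2^{O(h)}$
translates of $A$ cover most of the inputs of Alice, and likewise for
Bob. Once the players have named translates $u+A$ and $v+B$ that
contain their inputs, it remains to evaluate $F(u+x,v+y)-F(x,y)$,
which has lower degree. So the main task is to find one large zero
rectangle.

We find it over an infinite field. The first step replaces $f$ by
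homogeneous polynomials whose values, over a field of large constant
size, are short linear combinations of values of $f$. The
multiplication algorithm of Chudnovsky and Chudnovsky \cite{CC88}
carries this to arbitrarily large finite fields. (Chen and Ye
\cite{CY} used fast multiplication in a similar way for analytic
rank.) It follows that the new polynomials contain no inner product
of dimension more than $O(h)$, even on subvarieties. We call such
polynomials tame.

If a tame polynomial is multilinear, then its matrix of mixed
derivatives $\partial_x\partial_yF$ has rank $O(h)$. This rank is
Abelson's lower bound for protocols with smooth real messages
\cite{Abelson80}, and we use it for an upper bound. Near a point of
maximal rank, a Schur complement identity gives $O(h)$ equations in
$x$ and $O(h)$ equations in $y$ under which the interaction between
$x$ and $y$ disappears, up to $p$-th powers. In characteristic zero
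this is the mechanism behind Monge--Amp\`ere foliations \cite{BK77}.
Field extensions and Schur complements also appear in the proof of
Theorem~\ref{thm:zhang}. We turn the local equations into global ones
by taking homogeneous components. Such a passage from a smooth point
to a global decomposition is familiar from work on the rank of forms
\cite{Schmidt85,CM23,BL24}.

In small characteristic a polynomial is not determined by its
multilinear form. We deal with this by induction. If the derivative
of $F$ in a block of variables $u$ vanishes on a product of
varieties, then on another such product $F$ depends only on the
$p$-th powers of the variables in $u$, and this lowers the degree.

All of this is done over the perfect closure of a rational function
field $\F_q(\tau)$. There the Tsen--Lang theorem provides many
rational points, and setting $\tau=0$ gives a dense rectangle over
$\F_q$ at the cost of a constant factor in the exponent.

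\subsection{Organization}

Section~\ref{sec:prelim} fixes notation and collects facts about
varieties. Section~\ref{sec:lift} reduces $f$ to tame polynomials.
Section~\ref{sec:structure} proves the structure result for tame
polynomials. Section~\ref{sec:protocol} gives the protocol and proves
the three theorems.

\section{Preliminaries}\label{sec:prelim}

Logarithms are to base two. Until Section~\ref{sec:completing} we fix
a prime $p$, a polynomial $f\in\F_p[x,y]$ of degree at most $d$,
where $d\geq1$, and an admissible measure $\mu$. We put
$$h=1+\log\mu(f)\;,\qquad D=2(p-1)p^{2d}\;,$$
and we let $q$ be the least even power of $p$ with
$\sqrt q\geq4D+2$. Polynomials are formal, so we do not identify
$x_i^p$ with $x_i$. Powers and traces of vectors are taken
coordinatewise.

\begin{definition}
Let $E$ be a finite field of characteristic $p$. A function
$G:A\times B\to E$ is $m$-simple if
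$$G(a,b)=\sum_{i=1}^m c_i\,f(\sigma_i(a),\sigma'_i(b))$$
for some $c_i\in E$ and some maps $\sigma_i:A\to\F_p^n$ and
$\sigma'_i:B\to\F_p^n$. A polynomial is $m$-simple over $E$ if the
function that it defines on $E^n\times E^n$ is $m$-simple.
\end{definition}

Substituting into each side separately preserves this property, and a
linear combination of $t$ such functions is $tm$-simple.

\begin{lemma}\label{lem:simple}
If $G$ is $m$-simple and $\Tr:E\to\F_p$ is the trace, then
$\log\mu(\Tr\circ G)\leq pmh$.
\end{lemma}

\begin{proof}
Represent each $\Tr(c_i)$ by an integer in $\{1,\ldots,p\}$. Then
$\Tr\circ G$ is a sum of at most $pm$ functions
$f(\sigma_i(a),\sigma'_i(b))$. Apply the first two properties in
Definition~\ref{def:admissible}.
\end{proof}

\subsection{Varieties with few equations}

Let $K=\bigcup_{j\geq0}\F_q(\tau^{1/p^j})$ and let $\Kb$ be its
algebraic closure. The field $K$ is infinite and perfect. The order
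of vanishing at $\tau=0$ is a valuation on $K$ with residue field
$\F_q$. Topological terms refer to the Zariski topology over $\Kb$.

\begin{definition}
An $(s,\Delta)$-variety is the common zero set in $\Kb^N$ of at most
$s$ polynomials over $K$, each of degree at most $\Delta$ and with
constant term zero.
\end{definition}

We use the theorem of Tsen, Lang and Nagata \cite{Lang52,Nagata57} in
the following form: over $\F_q(\tau)$, any $r$ forms of degree $k$ in
more than $rk^2$ variables have a common nontrivial zero. The same
holds over $K$, because every finite subset of $K$ lies in a subfield
isomorphic to $\F_q(\tau)$.

\begin{lemma}\label{lem:points}
Let $X\subseteq\Kb^N$ be an $(s,\Delta)$-variety and let
$c=\lfloor s\rfloor\Delta(\Delta!)^2$.
\begin{enumerate}
\item Every subspace of $K^N$ of dimension more than $c$ contains a
nonzero vector all of whose multiples lie in $X$.
\item $X$ contains an irreducible closed set $Z$, of codimension at
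most $c$ in $\Kb^N$, in which the $K$-points are dense.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X^*\subseteq X$ be the cone defined by the homogeneous
components of the equations. Raising each component to a power, we
may define $X^*$ by at most $\lfloor s\rfloor\Delta$ forms of degree
$\Delta!$. So every subspace of $K^N$ of dimension more than $c$
contains a nonzero point of $X^*$. This proves the first claim.

The closure $Z^*$ of $X^*\cap K^N$ is a cone. Let $c'$ be its
codimension. A general subspace of dimension $c'$ meets $Z^*$ only at
the origin. As $K$ is infinite, some such subspace is defined over
$K$. Hence $c'\leq c$. Take $Z$ to be a component of $Z^*$ of largest
dimension.
\end{proof}

We recall some standard facts about such a set $Z$, say of
codimension $c$. It is defined over the perfect field $K$, and its
smooth $K$-points are dense. Every smooth $K$-point has a
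neighborhood on which the ideal of $Z$ is generated by $c$
polynomials $g_1,\ldots,g_c$ over $K$ with independent differentials.
If we move the origin to a $K$-point of $Z$ in this neighborhood,
then the natural map $K[[\xi]]\to K[[x]]/(g_1,\ldots,g_c)$ is an
isomorphism for a suitable subset $\xi$ of the coordinates.

Our variables will be divided into blocks. A \emph{block component}
of a power series is the sum of its terms that have a prescribed
degree in each block.

\begin{lemma}\label{lem:components}
Suppose that there are at most $\delta$ blocks. Let $e_1,\ldots,e_s$
be power series over $K$ with constant term zero, and let $H$ lie in
the ideal that they generate. Then every block component of $H$ of
degree at most $\delta$ vanishes on the
$((\delta+1)^\delta s,\delta)$-variety defined by the block
components of the $e_i$ of degree at most $\delta$.
\end{lemma}

\begin{proof}
Write $H=\sum_ie_iw_i$. A block component of $H$ of degree at most
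$\delta$ is a finite sum of products of a block component of some
$e_i$, of degree at most $\delta$, with a block component of $w_i$.
\end{proof}

\section{Passing to large fields}\label{sec:lift}

In this section we express $f$ through bihomogeneous polynomials that
are simple over $\F_q$. We then show that a simple polynomial
contains no large inner product over $\Kb$.

\subsection{A homogeneous lift}

When $d\geq p$ we cannot isolate the homogeneous parts of $f$ by
interpolation over $\F_p$. The next lemma gives substitutes for them,
of higher but still bounded degree.

\begin{lemma}\label{lem:lift}
For $1\leq i,j\leq p-1$ there is a polynomial $F_{ij}\in\F_p[x,y]$,
homogeneous of degree $ip^{2d}$ in $x$ and of degree $jp^{2d}$ in
$y$, that is $q^2$-simple over $\F_q$. These polynomials can be
chosen so that for all $x,y\in\F_p^n$,
\begin{equation}\label{eq:recover}
f(x,y)=f(x,0)+f(0,y)-f(0,0)+\sum_{i,j}F_{ij}(x,y)\;.
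\end{equation}
\end{lemma}

\begin{proof}
Regard $\Tr(z)=z+z^p+\cdots+z^{q/p}$ as a formal polynomial. Let
$k=ip^{2d}$ and $k'=jp^{2d}$, and let $F_{ij}$ be the coefficient of
$t^kt'^{k'}$ in $f(\Tr(tx),\Tr(t'y))$. It is homogeneous of the
stated degrees.

Every exponent $\nu$ of $t$ that occurs is a sum of at most $d$
powers of $p$, each at most $q/p$. So $\nu\leq d(q-1)$, and the base
$p$ digits of $\nu$ sum to at most $d$. We claim that
$\nu\equiv k\pmod{q-1}$ forces $\nu=k$. Since $0<k<q-1$, the
alternative is $\nu=k+m(q-1)$ with $1\leq m\leq d$. Then
$\nu\equiv-m\pmod{p^{2d}}$, so the lowest $2d$ digits of $\nu$ are
those of $(p^{2d}-1)-(m-1)$. They sum to at least
$2d(p-1)-(m-1)>d$, a contradiction. The same applies to $t'$.
Summing over the multiplicative group of $\F_q$, we get for
$x,y\in\F_q^n$ that
\begin{equation}\label{eq:lift}
F_{ij}(x,y)=\sum_{\lambda,\lambda'\in\F_q^*}
\lambda^{-k}\lambda'^{-k'}f(\Tr(\lambda x),\Tr(\lambda'y))\;.
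\end{equation}
Thus $F_{ij}$ is $q^2$-simple.

Now fix $x,y\in\F_p^n$. Let
$g(a,b)=\sum_{0\leq i,j\leq p-1}g_{ij}a^ib^j$ be the reduced
polynomial that computes $f(ax,by)$ on $\F_p^2$. Its degree is at
most $d$. Since $\Tr(\lambda x)=\Tr(\lambda)x$, the right side
of~\eqref{eq:lift} is unchanged if we replace $f$ by $g$ and $(x,y)$
by $(1,1)$. The argument above applies to $g$ as well, so
$F_{ij}(x,y)$ is the coefficient of $t^kt'^{k'}$ in
$g(\Tr(t),\Tr(t'))$. Adding fewer than $p$ powers of $p$ produces no
carries, so such a sum equals $ip^{2d}$ only if it consists of $i$
copies of $p^{2d}$. Hence $F_{ij}(x,y)=g_{ij}$. Finally,
$\sum_{i,j\geq1}g_{ij}=g(1,1)-g(1,0)-g(0,1)+g(0,0)$, which
gives~\eqref{eq:recover}.
\end{proof}

\subsection{Extension fields}

The following lemma is the method of \cite{CC88}, applied to products
of $D$ factors.

\begin{lemma}\label{lem:extension}
Let $F\in\F_q[x,y]$ have degree at most $D$ and be $m$-simple over
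$\F_q$. For every $e_0\geq1$ there are arbitrarily large multiples
$e$ of $e_0$ such that $F$ is $4Dem$-simple over $\F_{q^e}$.
\end{lemma}

\begin{proof}
As $q$ is a square, there are curves over $\F_q$ of genus
$g\to\infty$ with $(\sqrt q-1-o(1))g$ rational points \cite{GS95}.
For large $g$ we can therefore choose distinct rational points
$P_0,P_1,\ldots,P_N$ with $N=4Dg$. Choose a multiple $e$ of $e_0$
with $g\leq e\leq2g$. For large $g$ we have
$2g+1\leq q^{(e-1)/2}(\sqrt q-1)$, so the curve has a place $P$ of
degree $e$ \cite[Corollary 5.2.10]{Stichtenoth}.

Let $L(j)$ be the space of functions with a pole of order at most $j$
at $P_0$ and no other pole, and put $\ell=e+2g-1<4g$. By the
Riemann--Roch theorem, evaluation at $P$ maps $L(\ell)$ onto
$\F_{q^e}$. Since $D\ell<N$, evaluation at $P_1,\ldots,P_N$ is
injective on $L(D\ell)$. Hence there are $c_i\in\F_{q^e}$ with
$z(P)=\sum_{i=1}^Nc_iz(P_i)$ for all $z\in L(D\ell)$.

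For each $x\in\F_{q^e}^n$ fix $\tilde x\in L(\ell)^n$ with
$\tilde x(P)=x$. Then $F(\tilde x,\tilde y)\in L(D\ell)$, so
$$F(x,y)=\sum_{i=1}^Nc_i\,F(\tilde x(P_i),\tilde y(P_i))\;.$$
The arguments on the right lie in $\F_q^n$, and $N\leq4De$.
\end{proof}

\subsection{Tame polynomials}

\begin{definition}\label{def:tame}
Let $X,Y$ be closed subsets of affine spaces over $\Kb$. A polynomial
$F$ is $s$-tame on $X\times Y$ if the following holds. Let $t\geq1$,
let $c_1,\ldots,c_t\in\Kb$, and let $X_1\subseteq X^t$ and
$Y_1\subseteq Y^t$ be nonempty closed sets. Suppose that polynomial
maps $\alpha,\beta$ into $\Kb^r$ satisfy
\begin{equation}\label{eq:tame}
\sum_{i=1}^tc_iF(x^i,y^i)=
\langle\alpha(x^1,\ldots,x^t),\beta(y^1,\ldots,y^t)\rangle
\quad\mbox{on }X_1\times Y_1\;.
\end{equation}
Then $\dim\alpha(X_1)+\dim\beta(Y_1)\leq r+ts$.
\end{definition}

Here $x^1,\ldots,x^t$ are points of $X$, and
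$\langle\cdot,\cdot\rangle$ is the standard bilinear form. Tameness
depends only on the values of $F$ on $X\times Y$. It is preserved
when $X$ and $Y$ shrink or $s$ grows.

\begin{lemma}\label{lem:tame}
Let $F\in\F_q[x,y]$ have degree at most $D$ and be $m$-simple over
$\F_q$. Then $F$ is $8pDmh$-tame on $\Kb^n\times\Kb^n$.
\end{lemma}

\begin{proof}
Fix $t$, $r$, and bounds on the number and degrees of the polynomials
that describe $X_1,Y_1,\alpha,\beta$. Dimension is definable in
algebraically closed fields, so the existence of a counterexample
within these bounds is a first order statement with parameters in
$\F_q$. By the Lefschetz principle it is enough to rule out
counterexamples over $\overline{\F}_q$.

So assume~\eqref{eq:tame} over $\overline{\F}_q$, and let
$a=\dim\alpha(X_1)$ and $b=\dim\beta(Y_1)$. Passing to components, we
may assume that $X_1$ and $Y_1$ are irreducible. All the data are
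defined over some field $\F_{q^{e_0}}$. Let $Q=q^e$, where $e$ tends
to infinity through the values given by Lemma~\ref{lem:extension}. In
this proof only, implied constants may depend on everything except
$e$.

On a dense open subset of $X_1$, the fibers of $\alpha$ have
dimension $\dim X_1-a$ and bounded degree. Each has
$O(Q^{\dim X_1-a})$ points over $\F_Q$. By the Lang--Weil estimate
\cite{LW54}, the open subset has $(1+o(1))Q^{\dim X_1}$ points over
$\F_Q$. So there is a set $A$ of $\Omega(Q^a)$ such points on which
$\alpha$ is injective. In the same way we get a set $B$ of
$\Omega(Q^b)$ points of $Y_1$ over $\F_Q$ on which $\beta$ is
injective.

Let $G:A\times B\to\F_Q$ be the function in~\eqref{eq:tame}. The
right side of~\eqref{eq:tame} shows that $M_{\Tr\circ G}$ is a
submatrix of the character table of $\F_Q^r$, whose norm is
$Q^{r/2}$. The left side shows that $G$ is $4Demt$-simple. The third
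property in Definition~\ref{def:admissible} and
Lemma~\ref{lem:simple} now give
$$\frac{a+b-r}{2}\,e\log q-O(1)\leq\log\mu(\Tr\circ G)
\leq4pDemth\;.$$
Dividing by $e$ and taking the limit, we get
$a+b-r\leq t\cdot8pDmh$.
\end{proof}

\section{The structure of tame polynomials}\label{sec:structure}

Suppose that the variables $x$ are divided into one or more blocks,
and so are the variables $y$. A \emph{block form} is a polynomial
over $K$ that is homogeneous of a prescribed positive degree in each
block. The zero polynomial is allowed. The degree of a block form is
the sum of the prescribed degrees, so it is at least the number of
blocks. The goal of this section is the following result.

\begin{lemma}[Main Lemma]\label{lem:main}
For all $\delta,\Delta$ there are $C,\Delta'$, depending only on
$p,\delta,\Delta$, such that the following holds for all $s\geq1$.
Let $X,Y$ be $(s,\Delta)$-varieties, and let $F$ be a block form of
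degree $\delta$ that is $s$-tame on $X\times Y$. Then $F$ vanishes on
$X'\times Y'$ for some $(Cs,\Delta')$-varieties $X',Y'$.
\end{lemma}

Throughout the section, implied constants depend only on
$p,\delta,\Delta$. We write \emph{$O(s)$-variety} for an
$(O(s),O(1))$-variety.

\subsection{The case of multilinear forms}

We start with a local statement. The \emph{mixed Hessian} of
$G(x,y)$ is the matrix $(\partial_{x_i}\partial_{y_j}G)_{i,j}$.

\begin{lemma}\label{lem:local}
Let $G\in K[[x,y]]$ satisfy $G(x,0)=G(0,y)=0$. Suppose that its mixed
Hessian has rank $\rho$ at the origin, and that all its minors of
order $\rho+1$ are zero as power series. Then there are
$u_1,\ldots,u_\rho\in K[[x]]$ and $v_1,\ldots,v_\rho\in K[[y]]$, with
constant term zero, such that $G$ lies in the ideal generated by
these series and the $p$-th powers of the variables.
\end{lemma}

\begin{proof}
Order the variables so that the leading $\rho\times\rho$ minor is
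nonzero at the origin. For $j\leq\rho$ let
$$u_j=(\partial_{y_j}G)(x,0)\;,\qquad
v_j=(\partial_{x_j}G)(0,y)\;.$$
These series have constant term zero. Let $x'=(x_i)_{i>\rho}$ and
$y'=(y_j)_{j>\rho}$. By the formal inverse function theorem, $(u,x')$
and $(v,y')$ are coordinate systems. From now on derivatives are
taken in these coordinates and written as subscripts.

The change of coordinates multiplies the mixed Hessian by invertible
matrices on the left and on the right. The derivations $\partial_u$
are an invertible combination of the original
$\partial_{x_1},\ldots,\partial_{x_\rho}$, and similarly for
$\partial_v$. This has two consequences. First, the matrix $G_{uv}$
is invertible. Second, at $y=0$ the vector $G_v$ is a constant matrix
times $u$, and at $x=0$ the vector $G_u$ is a constant matrix times
$v$. Writing $P=G_{x'v}$ and $R=G_{uy'}$, we get
\begin{equation}\label{eq:boundary}
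P|_{y=0}=0\;,\qquad R|_{x=0}=0\;.
\end{equation}
Since the minors of order $\rho+1$ vanish, so does the Schur
complement of $G_{uv}$. That is,
\begin{equation}\label{eq:schur}
G_{x'y'}=P\,G_{uv}^{-1}R\;.
\end{equation}
Let $J$ be the ideal generated by the entries of $P$ and $R$. The
entries of $G_{x'y'}$ lie in $J^2$, so their first derivatives lie in
$J$. Differentiating with respect to $v$ and to $u$, we find that
\begin{equation}\label{eq:closed}
\mbox{all entries of $\partial_{y'_j}P$ and of $\partial_{x'_i}R$ lie
in $J$.}
\end{equation}

Now pass to the quotient by $u$, $v$ and the $p$-th powers of the
variables $x',y'$. This ring has a basis of monomials in $x',y'$ with
all exponents less than $p$, and the derivations $\partial_{x'_i}$
and $\partial_{y'_j}$ act on it. We claim that $P=R=0$ there.
Otherwise, take a monomial of least degree $\nu$ among those that
occur in their entries. Every monomial of an element of $J$ has
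degree at least $\nu$. By symmetry, suppose that the chosen monomial
occurs in $P$. By~\eqref{eq:boundary} it contains some $y'_j$, with
exponent between $1$ and $p-1$. Then $\partial_{y'_j}P$ contains a
monomial of degree $\nu-1$, which contradicts~\eqref{eq:closed}.

By~\eqref{eq:schur}, $G_{x'y'}=0$ in the quotient. Since
$G(x,0)=G(0,y)=0$, any monomial in the image of $G$ contains some
$x'_i$ and some $y'_j$. It would contribute a nonzero term to
$G_{x'_iy'_j}$, which no other monomial could cancel. So the image of
$G$ is zero.
\end{proof}

\begin{lemma}\label{lem:multilinear}
Lemma~\ref{lem:main} holds when $F$ has degree one in every block.
\end{lemma}

\begin{proof}
We first show that the mixed Hessian of $F$ has rank at most
$3\delta^2s$ at every point of $X\times Y$. Fix such a point, one
block of $x$ and one block of $y$. Freezing the other blocks leaves a
bilinear form, whose matrix is the corresponding block of the mixed
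Hessian. If its rank is $r$, write it as $\langle\alpha,\beta\rangle$
with $\alpha,\beta$ linear maps onto $\Kb^r$.

Let $X_1$ consist of the points of $X$ that agree with the fixed
point on the frozen blocks. It is nonempty and is defined by at most
$s$ equations in the free block. So it has codimension at most $s$ in
that block, and $\dim\alpha(X_1)\geq r-s$. Define $Y_1$ in the same
way. Tameness with $t=1$ gives $2(r-s)\leq r+s$, that is, $r\leq3s$.
Summing over the pairs of blocks gives the claimed bound.

Take $Z\subseteq X$ and $W\subseteq Y$ from the second part of
Lemma~\ref{lem:points}. At a pair of smooth points of $Z$ and $W$,
restrict the mixed Hessian to the two tangent spaces. Choose smooth
$K$-points $x^\circ\in Z$ and $y^\circ\in W$ for which the rank
$\rho$ of this restriction is maximal. Then $\rho=O(s)$. Let
$$H(x,y)=F(x^\circ+x,y^\circ+y)-F(x^\circ+x,y^\circ)
-F(x^\circ,y^\circ+y)+F(x^\circ,y^\circ)\;.$$

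In the shifted coordinates, let $g(x)$ and $g'(y)$ be the lists of
$O(s)$ local equations of $Z$ and $W$. Let $\xi$ and $\eta$ be local
coordinates on $Z$ and $W$ as in Section~\ref{sec:prelim}. Modulo
$(g,g')$, the polynomial $H$ equals a series $G\in K[[\xi,\eta]]$
with $G(\xi,0)=G(0,\eta)=0$. By the chain rule, the mixed Hessian of
$G$ is the restricted mixed Hessian of $F$. Its entries are regular
functions on a neighborhood of $(x^\circ,y^\circ)$ in $Z\times W$.
Its minors of order $\rho+1$ vanish at a dense set of points, so they
are zero.

By Lemma~\ref{lem:local} we can write $H=H_1+H_2$ in $K[[x,y]]$.
Here $H_1$ lies in an ideal with $O(s)$ generators, each a series in
$x$ alone or in $y$ alone with constant term zero, and $H_2$ lies in
the ideal of $p$-th powers of the variables. Take the block component
of degree one in every block. For $H$ it is $F$, and for $H_2$ it is
zero. So $F$ is a block component of $H_1$. By
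Lemma~\ref{lem:components}, $F$ vanishes on an $O(s)$-variety each of
whose equations involves only $x$ or only $y$. This variety is a
product $X'\times Y'$.
\end{proof}

\subsection{Lowering the degree of a block}

The next lemma concerns the variables of one player only. We write
$x=(u,w)$, where $u$ is one block and $w$ consists of the others.

\begin{lemma}\label{lem:frobenius}
Let $Q_1,\ldots,Q_r\in K[u,w]$ be homogeneous in each block, all with
the same positive block degrees, and of degree at most $\delta$. Let
$k$ be their degree in $u$. Suppose that the matrix
$(\partial Q_l/\partial u_i)_{l,i}$ has rank at most $s$ at every
point of an $(s,\Delta)$-variety. Then there are
$Q'_1,\ldots,Q'_r\in K[v,w]$ and an $O(s)$-variety on which
$$Q_l(u,w)=Q'_l(u^p,w)\qquad\mbox{for all }l\;.$$
If $p\nmid k$ then all $Q'_l$ are zero. Otherwise they are
homogeneous of degree $k/p$ in $v$, with the same block degrees in
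$w$ as the $Q_l$. The bounds do not depend on $r$.
\end{lemma}

\begin{proof}
Take $Z$ inside the given variety as in Lemma~\ref{lem:points}. Let
$g_1,\ldots,g_c$, where $c=O(s)$, generate its ideal on a
neighborhood of a smooth $K$-point. Consider the Jacobian, with
respect to $u$, of the list $g_1,\ldots,g_c,Q_1,\ldots,Q_r$. Among
the $K$-points of $Z$ in this neighborhood, choose $x^\circ$ at which
its rank $\rho$ is maximal. Then $\rho\leq c+s$, and the minors of
order $\rho+1$ vanish on $Z$.

Move the origin to $x^\circ$, and let $I$ be the ideal
$(g_1,\ldots,g_c)$ of $K[[u,w]]$. It contains these minors. After
reordering $u$, choose $\rho$ members of the list whose Jacobian with
respect to $u_1,\ldots,u_\rho$ is invertible at the origin. Subtract
their constant terms and call them $e_1,\ldots,e_\rho$. With
$u'=(u_i)_{i>\rho}$, the triple $(e,u',w)$ is a coordinate system.

For $i>\rho$ let $\partial_i$ be the derivative with respect to $u_i$
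in this system. By Cramer's rule, applying $\partial_i$ to any member
of the list gives a minor of order $\rho+1$ times a unit, or zero.
Hence $\partial_ig_j\in I$ and $\partial_iQ_l\in I$. The first
inclusion shows that $\partial_iI\subseteq I$. So every iterated
derivative of $Q_l$ of positive order in $u'$ lies in $I$.

We now use the projection from the proof of Cartier's descent theorem
\cite[Section 5]{Katz70},
$$\pi=\prod_{i>\rho}\;\sum_{j=0}^{p-1}
\frac{(-u_i)^j}{j!}\,\partial_i^{\,j}\;.$$
By the previous paragraph, $\pi Q_l\equiv Q_l\pmod I$. The $i$-th
factor of $\pi$ multiplies $u_i^m$ by
$\sum_{j<p}(-1)^j\binom mj$. By Lucas' theorem this is $1$ if
$p\mid m$ and $0$ otherwise. So $\pi Q_l$ is a series in $e$, $u'^p$
and $w$. Setting $e=0$ in it gives a series $Q^*_l$ such that, in
terms of the original polynomial $Q_l$,
$$Q_l(x^\circ+x)-Q_l^*(u^p,w)\in
(g_1,\ldots,g_c,e_1,\ldots,e_\rho)\;.$$
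Take the block component with the block degrees of $Q_l$. The first
term contributes $Q_l(x)$. The second contributes $Q'_l(u^p,w)$ with
$Q'_l$ as in the statement. The generators on the right do not depend
on $l$, so Lemma~\ref{lem:components} finishes the proof.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
We prove the lemma for all $\Delta$ at once, by induction on $\delta$
and, for fixed $\delta$, by downward induction on the number of
blocks. If there are $\delta$ blocks then Lemma~\ref{lem:multilinear}
applies. Otherwise some block $u$ has degree $k\geq2$. By symmetry we
may write $x=(u,w)$.

\medskip\noindent\emph{Step 1: the derivative in $u$.}
Add a new block $z$, of the same size as $u$, to the side of $x$, and
let
$$F^\flat(u,z,w;y)=\sum_iz_i\,
\frac{\partial F}{\partial u_i}(u,w;y)\;.$$
This is a block form of degree $\delta$ with one more block. Fix
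distinct $\lambda_0,\ldots,\lambda_k\in K$. By interpolation there
are $\gamma_j\in K$ with
$$F^\flat(u,z,w;y)=\sum_{j=0}^k\gamma_jF(u+\lambda_jz,w;y)\;.$$
Let $X^\flat$ be the set of $(u,z,w)$ such that
$(u+\lambda_jz,w)\in X$ for all $j$. It is a
$((k+1)s,\Delta)$-variety.

The maps $(u,z,w)\mapsto(u+\lambda_jz,w)_{j}$ and
$y\mapsto(y,\ldots,y)$ are linear and injective, so they have linear
left inverses. Through them, an identity~\eqref{eq:tame} for
$F^\flat$ with $t$ terms becomes one for $F$ with $(k+1)t$ terms,
with the same $r$ and the same images in $\Kb^r$. Thus $F^\flat$ is
$(k+1)s$-tame on $X^\flat\times Y$. By induction, $F^\flat$ vanishes
on a product $X''\times Y''$ of $O(s)$-varieties.

\medskip\noindent\emph{Step 2: a Jacobian of low rank.}
Let $\cal U$ be the $\Kb$-span of the polynomials $F(\cdot,y)$ with
$y\in Y''$. It is stable under the Galois group of the perfect field
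$K$, so it has a basis $Q_1,\ldots,Q_r$ over $K$. Extend the dual
basis to linear functionals on polynomials in $x$, defined over $K$,
and apply them to $F(\cdot,y)$. This gives $b_l\in K[y]$, with the
same block degrees in $y$ as $F$, such that
\begin{equation}\label{eq:basis}
F(x,y)=\sum_{l=1}^rQ_l(x)b_l(y)\qquad\mbox{whenever }y\in Y''\;.
\end{equation}

Let $X_2=\{(u,w):(u,0,w)\in X''\}$, an $O(s)$-variety. For
$(u,w)\in X_2$, the set of $z$ with $(u,z,w)\in X''$ is nonempty and
is defined by $O(s)$ equations. So it has codimension $O(s)$. Each
such $z$ satisfies $\sum_iz_i(\partial Q/\partial u_i)(u,w)=0$ for
all $Q\in{\cal U}$, because $F^\flat$ vanishes on $X''\times Y''$.
Hence $(\partial Q_l/\partial u_i)_{l,i}$ has rank $O(s)$ on $X_2$.

Lemma~\ref{lem:frobenius} gives polynomials $Q'_l$ and an
$O(s)$-variety $X_3$. Put $F'(v,w;y)=\sum_lQ'_l(v,w)b_l(y)$ and
$\Phi(u,w)=(u^p,w)$. By~\eqref{eq:basis},
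\begin{equation}\label{eq:descend}
F(x,y)=F'(\Phi(x),y)\qquad\mbox{on }X_3\times Y''\;.
\end{equation}
If $p\nmid k$ then $F'=0$ and we are done.

\medskip\noindent\emph{Step 3: a form of lower degree.}
If $p\mid k$ then $F'$ is a block form of degree
$\delta-k+k/p<\delta$. For each equation $a$ of $X\cap X_3$ there is
a polynomial $\tilde a$ over $K$, of degree at most $p\deg a$, with
$\tilde a\circ\Phi=a^p$. These polynomials define an $O(s)$-variety
$X_4$ with $\Phi^{-1}(X_4)=X\cap X_3$.

We claim that $F'$ is $s$-tame on $X_4\times(Y\cap Y'')$. Given an
identity~\eqref{eq:tame} for $F'$, pull back $X_1$ and $\alpha$ by
$\Phi$ in each of the $t$ arguments. By~\eqref{eq:descend} this gives
such an identity for $F$ on $X\times Y$. The image of $\alpha$ does
not change, since $\Phi$ is a bijection on points over $\Kb$. This
proves the claim.

By induction, $F'$ vanishes on a product $X_5\times Y_5$ of
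$O(s)$-varieties. By~\eqref{eq:descend}, $F$ vanishes on the product
of the $O(s)$-varieties $X'=X_3\cap\Phi^{-1}(X_5)$ and
$Y'=Y''\cap Y_5$.
\end{proof}

\section{The protocol}\label{sec:protocol}

We now return to $\F_q$. In the next two lemmas, implied constants
depend only on $p$, $d$ and $m$.

\subsection{Finding a large rectangle}

\begin{lemma}\label{lem:rectangle}
Let $F\in\F_q[x,y]$ have degree at most $D$, be homogeneous of
positive degree in each of $x$ and $y$, and be $m$-simple over
$\F_q$. Then $F$ vanishes on $A\times B$ for some sets
$A,B\subseteq\F_q^n$ of density at least $2^{-O(h)}$.
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:tame} and~\ref{lem:main}, $F$ vanishes on a
product $X'\times Y'$ of $(O(h),O(1))$-varieties. Let
${\cal O}\subset K$ be the valuation ring at $\tau=0$. Let $A$ and
$B$ be the images of $X'\cap{\cal O}^n$ and $Y'\cap{\cal O}^n$ under
reduction to $\F_q^n$. The coefficients of $F$ lie in $\F_q$, so $F$
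vanishes on $A\times B$.

Let $c=O(h)$ be the integer that Lemma~\ref{lem:points} gives for
$X'$. If $n\leq c$ then $A$ has density at least $q^{-c}$, since
$0\in A$. Otherwise let $V\subseteq\F_q^n$ be any subspace of
dimension $c+1$. Its $K$-span contains a nonzero vector all of whose
multiples lie in $X'$. Scale this vector so that the least valuation
of a coordinate is zero. Its reduction is a nonzero element of
$A\cap V$. Averaging over $V$, we see that $A$ contains at least a
$q^{-c-1}$ fraction of the nonzero vectors. The same argument applies
to $B$.
\end{proof}

\subsection{Reducing the degree}

Translates of the rectangle will cover most inputs. For the remaining
inputs we use the usual self-reduction of polynomials along lines
\cite{BF90}, which each player can carry out deterministically.

\begin{lemma}\label{lem:protocol}
Let $F\in\F_q[x,y]$ have degree at most $D$ and be $m$-simple over
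$\F_q$. Then $F$ can be evaluated on $\F_q^n\times\F_q^n$ by a
deterministic protocol with $O(h)$ bits and $O(1)$ rounds.
\end{lemma}

\begin{proof}
We use induction on the degree, for all $m$ at once. A polynomial in
the variables of one player is evaluated with $O(1)$ bits. This
covers degree zero. Since $D<q-1$, the part of $F$ of degree $k$ in
$x$ and $k'$ in $y$ equals
$$\sum_{\lambda,\lambda'\in\F_q^*}
\lambda^{-k}\lambda'^{-k'}F(\lambda x,\lambda'y)\;,$$
so it is $q^2m$-simple. There are $O(1)$ parts and the players
evaluate them one by one. We may therefore assume that $F$ is
homogeneous of positive degree in each of $x$ and $y$.

Take $A,B$ from Lemma~\ref{lem:rectangle}, both of density at least
$\eta=2^{-O(h)}$. If we choose $\lceil\eta^{-1}\ln(2D+2)\rceil$
random translates of $A$, the expected fraction of points that they
miss is at most $1/(2D+2)$. So there is a set $U$ of size $2^{O(h)}$
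such that $U+A$ misses at most this fraction of $\F_q^n$. Choose $V$
for $B$ in the same way. Fix distinct
$\lambda_0,\ldots,\lambda_D\in\F_q^*$, and $\gamma_i\in\F_q$ such
that $P(0)=\sum_i\gamma_iP(\lambda_i)$ for all univariate $P$ of
degree at most $D$.

For any $x$ and a uniformly random $z$, each point $x+\lambda_iz$ is
uniform. By the union bound, Alice can find $z$ such that
$$x+\lambda_iz=u_i+a_i\;,\qquad u_i\in U,\ a_i\in A\;,
\qquad i=0,\ldots,D\;.$$
Bob likewise finds $z'$ with $y+\lambda_jz'=v_j+b_j$, where
$v_j\in V$ and $b_j\in B$. They announce all the $u_i$ and $v_j$,
which takes $O(h)$ bits. Both now know the polynomials
$$G_{ij}(a,b)=F(u_i+a,v_j+b)-F(a,b)\;.$$
These are $2m$-simple and have lower degree than $F$. Since
$F(a_i,b_j)=0$, interpolation gives
$$F(x,y)=\sum_{i,j}\gamma_i\gamma_jF(u_i+a_i,v_j+b_j)
=\sum_{i,j}\gamma_i\gamma_jG_{ij}(a_i,b_j)\;.$$
Alice holds $a_i$ and Bob holds $b_j$. By induction they can evaluate
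each of the $(D+1)^2$ terms with $O(h)$ bits and $O(1)$ rounds.
\end{proof}

\subsection{Completing the proofs}\label{sec:completing}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Alice sends $f(x,0)$ and Bob sends $f(0,y)$. The polynomials $F_{ij}$
of Lemma~\ref{lem:lift} have degree at most $D$ and are $q^2$-simple.
By Lemma~\ref{lem:protocol} the players evaluate all of them with
$O_{p,d}(h)$ bits and $O_{p,d}(1)$ rounds. They then obtain $f(x,y)$
from~\eqref{eq:recover}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Let $\mu(g)$ be the complex rank of $M_g$. Rank does not grow when
rows and columns are deleted or repeated, and it is submultiplicative
under entrywise products. Also
$|A||B|=\|M_g\|_F^2\leq\mu(g)\|M_g\|^2$. So $\mu$ is admissible.

Let $P$ be a polynomial of degree at most $d$ that computes $f$, and
put $f^*(x,y)=P(x^{p-1},y^{p-1})$ on $\F_p^n\times\F_p^n$. This
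function has degree at most $d(p-1)$ and extends $f$. Its $0/1$
matrix $N$ is obtained from that of $f$ by repeating rows and
columns. Since $M_{f^*}$ is the all ones matrix plus $(\omega-1)N$,
we have $\mu(f^*)\leq\rank(f)+1$. Apply Theorem~\ref{thm:general} to
$f^*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sign}]
By Theorem~\ref{thm:general} it is enough to check that $\rank_\pm$
and $\mc$ are admissible for $p=2$. The first property is immediate.
The second follows by taking entrywise products of the matrices, or
tensor products of the vectors. For sign rank, the third property is
Forster's theorem \cite{Forster02}. For margin complexity, take
optimal vectors $u_a,v_b$ for $g$. Then
$$|A||B|\leq\sum_{a,b}(-1)^{g(a,b)}\langle u_a,v_b\rangle
\leq\|M_g\|\Big(\sum_a\|u_a\|^2\Big)^{1/2}
\Big(\sum_b\|v_b\|^2\Big)^{1/2}\;,$$
and the right side is at most $\|M_g\|\sqrt{|A||B|}\,\mc(g)$.
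\end{proof}

\section{Conclusions}

For polynomials of bounded degree over a fixed prime field, the rank
lower bound is tight up to a constant factor. The main question left
open is how this factor depends on the degree. Our lift has degree
exponential in $d$, and the inductions lose much more. We do not know
whether a factor $2^{O(d)}$, as in Theorem~\ref{thm:zhang}, is
possible for all polynomials. Such a bound would extend the log-rank
conjecture to degree $O(\log\log\rank(f))$.

The proof of Theorem~\ref{thm:sign} uses characteristic two, where a
sum of functions corresponds to a product of signs. It would be
interesting to know whether sign rank also determines the complexity
of Boolean functions of bounded degree in odd characteristic.

\end{document}
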